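\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\CC{\mathbb{C}}\def\QQ{\mathbb{Q}}\def\RR{\mathbb{R}}\def\ZZ{\mathbb{Z}}
\def\ii{\mathrm{i}}\def\al{\alpha}\def\be{\beta}\def\la{\lambda}
\def\h{\mathfrak{h}}\def\D{\mathcal{D}}\def\G{\mathcal{G}}\def\V{\mathcal{V}}
\DeclareMathOperator\Rep{Rep}\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Hom{Hom}\DeclareMathOperator\Vect{Vec}
\DeclareMathOperator\lk{lk}\DeclareMathOperator\slk{sl}
\DeclareMathOperator\sgn{sgn}\DeclareMathOperator\sign{sign}

\begin{document}
\title[Orbifolds of lattice vertex algebras]{Orbifolds of lattice vertex algebras under an arbitrary finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

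\begin{abstract}
Let $Q$ be a positive-definite even lattice and $G$ a finite group of automorphisms of the lattice vertex algebra $V_Q$. We determine the modular tensor category of $V_Q^G$-modules for all $Q$ and $G$. When $G$ preserves the Heisenberg subalgebra, we prove that the three-manifold invariants defined by the twisted $V_Q$-modules are given by a Gauss sum and a signature defect, as predicted by Chern--Simons theory with a disconnected gauge group. This formula characterizes the category, and a general $G$ is treated through its Sylow subgroups. For unimodular $Q$, it computes the anomaly of $G$, including the part that abelian subgroups do not detect.
\end{abstract}

\maketitle

\section{Introduction}

Vertex algebras give an algebraic form to chiral conformal field theory, and the algebras $V_Q$ attached to even lattices are among their basic examples. Many others are obtained from these by taking the invariants $V_Q^G$ of a finite group $G$, called an orbifold, and then adjoining twisted modules. The moonshine module was built in this way, with $G$ of order two \cite{FLM}.

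The general theory of orbifolds is now in place. If $V$ is strongly rational, then so is $V^G$. This was proved for solvable groups in \cite{Mi,CM}, and for all finite groups by Riesen \cite{R}, using work of McRae \cite{Mc}. Hence the $V_Q^G$-modules form a modular tensor category, and the irreducible ones are found inside twisted $V_Q$-modules. These theorems do not say \emph{which} modular tensor category is obtained.

For isometries of order two, Bakalov and Elsinger classified the irreducible modules \cite{BE}, and Galindo, Lentner and M\"oller computed the tensor structure \cite{GLM}. Modules and modular transformations for isometries of prime order are treated in \cite{BEKT}. For unimodular $Q$, the category is governed by a class in $H^3(G,U(1))$, the anomaly. It has been computed for cyclic groups \cite{EMS} and for permutations \cite{EG}; see also \cite{JF}. For groups that fix all irreducible $V_Q$-modules, the form of the category is described in \cite{GR}. The main difficulty in general is the following. The untwisted modules determine the category only up to a $3$-cocycle on $G$, and the conformal weights of twisted modules see only its restrictions to cyclic subgroups.

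In this paper, we determine the category for every $Q$ and every finite $G\subset\Aut V_Q$. The twisted modules define an invariant $\tau(Y)$ of closed three-manifolds $Y$ with a principal $G$-bundle. When $G$ preserves the Heisenberg subalgebra, we prove that
\begin{equation}\label{intro}
\tau(Y)=\sqrt{\frac{|H_1(Y;Q^*/Q)|}{|H_0(Y;Q^*/Q)|}}\;e^{\pi\ii\rho(Y)/4}\;
\sgn\!\sum_{x\in \mathrm{Tors}\,H_1(Y;Q)}\!\chi(x)\,e^{\pi\ii\slk(x)} .
\end{equation}
Here the coefficients are twisted by the bundle, $\rho$ is the signature defect of $\RR\otimes Q$, $\slk$ is the self-linking number, and $\sgn z=z/|z|$, with $\sgn0=0$. The phase $\chi$ records how $G$ acts on the vectors $e^\al$. Theorem \ref{main} proves \eqref{intro} with Wilson lines inserted. Theorem \ref{unique} shows that it singles out the category for an arbitrary finite $G$. We do not give closed formulas for the associativity constraints: they are fixed by the theorem and can be found from it by a finite computation.

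Formula \eqref{intro} is what Witten's semiclassical method \cite{W} predicts for a Chern--Simons theory whose gauge group is an extension of $G$ by a torus. The relation of such theories to orbifolds was proposed in \cite{MS,DW}, and global anomalies of orbifolds were studied in \cite{FV}. For $G=1$, the formula is a known consequence of reciprocity for Gauss sums \cite{De}.

Our proof does not construct any twisted intertwining operator. We first show that the ratio of the two sides of \eqref{intro} is a bordism invariant, hence a class in $H^3(G,U(1))$. This class does not change when $Q$ is replaced by a sublattice of finite index; related changes of lattice are used in \cite{JF,GLM}. It therefore depends only on the rational quadratic space $\QQ\otimes Q$. We can then enlarge a Sylow subgroup of $G$ to an iterated wreath product, where the class is detected by the base and by cyclic subgroups. This step follows ideas of Roquette \cite{Ro} and Quillen \cite{Qu}. For a cyclic group, the formula reduces to the known weight of the twisted vacuum.

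Section \ref{sprel} collects the results that we use. The main theorems are proved in Section \ref{smain}. Section \ref{sex} applies them to unimodular lattices.

\section{Twisted modules and three-manifolds}\label{sprel}

\subsection{Lattice vertex algebras}
Let $Q$ be a positive-definite even lattice of rank $c$. Put $\h=\RR\otimes Q$ and $A=Q^*/Q$. We have $V_Q=\mathcal F\otimes\CC_\varepsilon[Q]$, where $\mathcal F$ is the Heisenberg vertex algebra. The twisted group algebra $\CC_\varepsilon[Q]$ has a basis $e^\al$ with
\begin{equation}\label{comm}
e^\al e^\be=\varepsilon(\al,\be)e^{\al+\be}=(-1)^{(\al|\be)}e^\be e^\al ,
\end{equation}
and $\varepsilon=\pm1$ is bimultiplicative. The irreducible modules are the $V_{\la+Q}$, $\la\in Q^*$, and their fusion rules are those of the group $A$ \cite{DL}.

An action of a finite group $G$ on $V_Q$, not necessarily faithful, is called \emph{monomial} if it preserves $\mathcal F$. Then $G$ acts on $Q$ by isometries, and $ge^\al=\eta_g(\al)e^{g\al}$ for some $\eta_g(\al)\in\CC^\times$. The action is called \emph{standard} if $\varepsilon=1$ and all $\eta_g=1$. Every positive-definite rational quadratic space with a $G$-action contains a lattice with a standard action: take a $G$-stable lattice with all inner products even.

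\begin{lemma}\label{lstd}
After rescaling the vectors $e^\al$, a monomial action on $V_Q$ restricts to the standard action on $V_{Q_0}$, where $Q_0=2|G|Q$.
\end{lemma}
\begin{proof}
On $2Q$ the cocycle $\varepsilon$ is trivial, so $\eta$ is a $1$-cocycle of $G$ with values in $\Hom(2Q,\CC^\times)$. Hence $\eta_g(|G|\al)=\eta_g(\al)^{|G|}=t(g\al)/t(\al)$ for a character $t$ of $2Q$. Replace $e^{|G|\al}$ by $t(\al)e^{|G|\al}$.
\end{proof}

Suppose that $g$ acts monomially, has order $m$, and has eigenvalues $e^{2\pi\ii a_1},\dots,e^{2\pi\ii a_c}$ on $\CC\otimes\h$ with all $0<a_j<1$. By the construction of twisted modules \cite{BK}, the weights of every $g$-twisted module lie in
\begin{equation}\label{weight}
\frac14\sum_{j=1}^c a_j(1-a_j)+\frac1m\ZZ .
\end{equation}

\subsection{The category of twisted modules}\label{scat}
We use the following result.

\begin{theorem}[\cite{R,Mc,Ki}]\label{torb}
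Let $V$ be strongly rational and $G\subset\Aut V$ finite. Then $V^G$ is strongly rational. The $g$-twisted $V$-modules, $g\in G$, form a $G$-crossed ribbon fusion category $\D(V,G)=\bigoplus_g\D_g$, with twist $e^{2\pi\ii L_0}$. Its neutral component is $\Rep V$ with the natural $G$-action, and its equivariantization is $\Rep V^G$.
\end{theorem}

For $V=V_Q$, all irreducible $V^G$-modules other than $V^G$ have positive weight, so all dimensions are positive \cite{DJX}. If $G$ does not act faithfully, $\D(V,G)$ denotes the pullback from its image. This construction commutes with pullback along group homomorphisms. It takes $V\otimes V'$ to the graded Deligne product $\D\boxtimes_G\D'=\bigoplus_g\D_g\boxtimes\D'_g$.

Let $V_0\subset V$ be a $G$-stable strongly rational conformal subalgebra on which $G$ acts faithfully. Then $V$ is a $G$-equivariant commutative separable algebra in $\Rep V_0$, and $\D(V,G)$ is the category of its local modules in $\D(V_0,G)$; see \cite{CKM,GLM}. Here a module is local if the action of the algebra is unchanged when the algebra is carried once around the module.

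Finally, any two $G$-crossed braided extensions of $\Rep V$ that induce the same categorical action on $\Rep V$ are related by
\begin{equation}\label{torsor}
\D'\simeq\D\boxtimes_G\Vect_G^{\omega},\qquad\omega\in H^3(G,U(1)),
\end{equation}
through an equivalence that is the identity on the $G$-category $\Rep V$ \cite{ENO}. We give all such extensions the spherical structure with positive dimensions.

\subsection{Invariants of three-manifolds}\label{sinv}
A \emph{$G$-manifold} is a closed connected oriented three-manifold $Y$ with a principal $G$-bundle. A $G$-module defines a local system on $Y$, denoted by the same letter.

Let $\D$ be a $G$-crossed ribbon extension of $\Rep V_Q$. Put $D=|A|^{1/2}$ and $\xi=e^{2\pi\ii c/8}$. Present $Y$ by surgery on a framed link $\ell\subset S^3$ with $k$ components, whose linking matrix has signature $\sigma(\ell)$. Color a component with meridian holonomy $g$ by $\sum_X(\dim X)X$, where $X$ runs over the simple objects of $\D_g$. For a colored ribbon graph $W$ in the complement of $\ell$, let $F(\ell\cup W)$ be the evaluation in $\D$.

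\begin{theorem}[\cite{T,TV2}]\label{thqft}
The number
\begin{equation}\label{tau}
\tau_Y(W)=\xi^{-\sigma(\ell)}D^{-k-1}F(\ell\cup W)
\end{equation}
depends only on the $G$-manifold $Y$ and the graph $W\subset Y$.
\end{theorem}

By \eqref{tau}, these invariants are compatible with pullback and multiplicative under $\boxtimes_G$. They satisfy
\begin{equation}\label{sum}
\tau_{Y\#Y'}(W\sqcup W')=D\,\tau_Y(W)\,\tau_{Y'}(W'),\qquad \tau_{S^1\times S^2}(\emptyset)=1,
\end{equation}
for any holonomy around $S^1$. For $\Vect_G^\omega$, the invariant is the value $\omega(Y)$ of $\omega$ on the fundamental class \cite{TV1,TV3}; this fixes our sign convention for $\omega$.

A surgery is called \emph{flat} if the holonomy along each component of its framed link $K$ is trivial. Being related by a flat surgery is an equivalence relation. Let $Y$ be obtained from $Y_0$ by flat surgery on a link $K$ with $k$ components, and let $N$ be the trace of the surgery. Then \eqref{tau} gives
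\begin{equation}\label{surg}
\tau_Y(W)=\xi^{-\sigma(N)}D^{-k}\sum_{a\in A^k}\tau_{Y_0}(W\sqcup aK),
\end{equation}
where $aK$ denotes $K$ colored by the simple objects $a_1,\dots,a_k$.

The bordism group of $G$-manifolds is the finite group $H_3(G)=H_3(G,\ZZ)$. Two bordant $G$-manifolds whose holonomies are onto $G$ are related by a flat surgery, since the $1$-handles and $3$-handles of a bordism can then be traded for $2$-handles. Any holonomy becomes onto after adding copies of $S^1\times S^2$. We conclude:
\begin{itemize}
\item[(B)] \emph{A function of $G$-manifolds that is invariant under flat surgery, is multiplicative under $\#$, and equals $1$ on every $S^1\times S^2$ is a character of $H_3(G)$.}
\end{itemize}

\subsection{The signature defect}
If $n$ copies of $Y$ bound a four-manifold $N$ with a $G$-bundle, put
\[
\rho(Y)=\frac1n\bigl(\sigma(N;\h)-c\,\sigma(N)\bigr),
\]
where $\sigma(N;\h)$ is the signature with coefficients in $\h$. This number is independent of $N$ \cite{APS}. It is additive under $\#$ and vanishes on $S^1\times S^2$. For a bordism $N$ from $Y_0$ to $Y$, we have
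\begin{equation}\label{rho}
\rho(Y)-\rho(Y_0)=\sigma(N;\h)-c\,\sigma(N).
\end{equation}
Let $G=\langle g\rangle$ be cyclic of order $m$. Let $Y_m$ be the result of $+m$ surgery on the unknot, with meridian holonomy $g$. It generates $H_3(G)$. With $a_j$ as in \eqref{weight}, the formula of \cite[Lemma 3.1]{CG} reads
\begin{equation}\label{lens}
\rho(Y_m)=\sum_{j=1}^c\bigl(2m\,a_j(1-a_j)-1\bigr).
\end{equation}

\section{Determination of the category}\label{smain}

Until Theorem \ref{unique}, the action of $G$ on $V_Q$ is monomial, and $\tau$ is the invariant of $\D(V_Q,G)$. We write $\doteq$ for equality up to a positive factor that does not depend on the graph $W$.

\subsection{Wilson graphs and Gauss sums}
Let $\V$ be the strict ribbon category with simple objects $\la\in Q^*$, tensor product $\la+\mu$, braiding $e^{\pi\ii(\la|\mu)}$ and twist $e^{\pi\ii(\la|\la)}$. The group $G$ acts strictly on it. For each $\la\in Q^*$, let $M_\la$ be the module $V_{\la+Q}$ together with a chosen Heisenberg highest-weight vector $m_\la$ of charge $\la$. We take $m_0$ to be the vacuum.

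\begin{lemma}\label{lfun}
The assignment $\la\mapsto M_\la$ is a $G$-equivariant ribbon functor from $\V$ to $\Rep V_Q$.
\end{lemma}
\begin{proof}
There is a unique intertwining operator with
\[
\mathcal Y(m_\la,z)m_\mu=z^{(\la|\mu)}m_{\la+\mu}+\cdots
\]
\cite{DL}, and we use it as the tensor structure. On the vectors $m_\la,m_\mu,m_\nu$, both the product and the iterate of these operators have leading matrix coefficient $(z-w)^{(\la|\mu)}z^{(\la|\nu)}w^{(\mu|\nu)}$. Hence the associator is trivial. Skew-symmetry gives the braiding, and the weight of $m_\la$ gives the twist. There is a unique isomorphism $g\cdot M_\la\to M_{g\la}$ taking $m_\la$ to $m_{g\la}$. By uniqueness, these isomorphisms are compatible with composition in $G$ and with $\mathcal Y$.
\end{proof}

A \emph{Wilson graph} in $Y$ is a ribbon graph whose strands are labeled by parallel sections of $Q^*$. At each coupon, the incoming and outgoing labels must have the same sum. We color the coupons by the identity of $\V$, and evaluate $\tau_Y$ by Lemma \ref{lfun}.

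A Wilson graph $W$ has a class $[W]\in H_1(Y;Q^*)$, and every class arises in this way. If $[W]$ is torsion, define $\slk(W)=\lk(W,W^+)\in\QQ$. Here $W^+$ is the push-off of $W$ normal to its ribbon, and linking numbers are formed with the inner product on $\h$.

Suppose that all labels of a Wilson graph $X$ lie in $Q$. Since $G$ permutes the lines $\CC e^\al$, we can choose a nonzero parallel vector in $\CC e^\al$ along each strand labeled $\al$; we put a coupon on each closed strand. Multiplying these vectors in $\CC_\varepsilon[Q]$, in the order in which they meet the coupon, set
\[
\chi(X)=\prod_{\text{coupons}}\frac{\text{product of the incoming vectors}}{\text{product of the outgoing vectors}} .
\]
This is independent of the choices. We have $|\chi(X)|=1$, because the finite group $G$ preserves a multiplicative norm on the lines $\CC e^\al$. Define the \emph{Gauss sum}
\begin{equation}\label{gauss}
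\G_Y(W)=\sum_x\chi(X)\,e^{\pi\ii\slk(W\sqcup X)} .
\end{equation}
The sum is over the finitely many $x\in H_1(Y;Q)$ for which $[W]+x$ is torsion, and $X$ is a $Q$-labeled graph representing $x$.

\begin{lemma}\label{lrules}
The summand in \eqref{gauss} depends only on $x$. Moreover:
\begin{enumerate}
\item[(i)] $|\tau_Y(W)|$ depends only on $[W]$. For torsion $[W]$, so do $\tau_Y(W)e^{-\pi\ii\slk(W)}$ and $\G_Y(W)e^{-\pi\ii\slk(W)}$.
\item[(ii)] For every $Q$-labeled graph $X$, we have $\chi(X)\tau_Y(W\sqcup X)=\tau_Y(W)$ and $\chi(X)\G_Y(W\sqcup X)=\G_Y(W)$.
\item[(iii)] All graphs colored by simple $V_Q$-modules on which $\tau_Y$ is nonzero have the same class in $H_1(Y;A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Homologous graphs are connected by a sequence of changes inside balls. In a ball, a blackboard-framed tangle evaluates in $\V$ to $e^{\pi\ii w}$, where $w$ is the sum of $\pm(\la|\mu)$ over its crossings. Replacing the tangle changes $\slk$ by the change in $w$. This proves (i). For labels in $Q$, relation \eqref{comm} shows that $\chi^{-1}$ also changes by the change in $e^{\pi\ii w}$. Passing a strand of $X$ through a strand of $W$ changes $\slk$ by an even integer. So the summand in \eqref{gauss} depends only on $x$.

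A vector $u\in\CC e^\al$ defines an isomorphism $M_\al\to V_Q$ with $m_\al\mapsto u$. These isomorphisms turn the strands of $X$ into unit objects, and turn a coupon into the ratio of its outgoing to its incoming product. This proves (ii) for $\tau$. For $\G$, shift the summation variable.

For (iii), represent $s\in H_2(Y;A)$ by a cellular cycle in general position with respect to $W$. In each $2$-cell, create a small loop colored by its coefficient, and expand it toward the boundary of the cell. Crossing $W$ produces the total factor $e^{\pm2\pi\ii\,s\cdot[W]}$. Along each $1$-cell the colors sum to zero, so the loops can then be removed, at the cost of a scalar $\phi(s)$ independent of $W$. Thus $\tau_Y(W)\ne0$ forces $\phi(s)e^{\pm2\pi\ii\,s\cdot[W]}=1$ for all $s$. The intersection pairing between $H_2(Y;A)$ and $H_1(Y;A)$ is perfect, so this determines the class of $W$.
\end{proof}

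\subsection{Surgery}
We call $Y$ \emph{acyclic} if $H_1(Y;\h)=0$. Then also $H_2(Y;\h)=0$, by duality.

\begin{lemma}\label{lacyc}
Every $G$-manifold is related by a flat surgery to an acyclic one. On an acyclic $Y$, the function $\G_Y$ is not identically zero, and $\tau_Y$ is a constant multiple of it.
\end{lemma}
\begin{proof}
Choose a framed link with $k$ components whose lifts are closed curves generating the first homology of the total space of the bundle. Let $E$ be its exterior. The map $\h^k\oplus\h^k=H_1(\partial E;\h)\to H_1(E;\h)$ is onto, and its kernel $\Lambda$ is Lagrangian. Surgery with all framings shifted by $n$ is acyclic when $\Lambda$ is transversal to $\{(na,a)\}$. This is the nonvanishing of a polynomial in $n$. The polynomial is nonzero at $n=\ii$, because a nonzero vector $(\ii a,a)$ pairs nontrivially with its complex conjugate. So a suitable integer $n$ exists.

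Now let $Y$ be acyclic. The finite groups $H=H_1(Y;Q)$ and $H'=H_1(Y;Q^*)$ are dual under the linking pairing. The natural map $j\colon H\to H'$ is self-adjoint, so $jH$ is the annihilator of $\ker j$. Put $\kappa(x)=\chi(X)e^{\pi\ii\slk(X)}$ for $x\in H$. By Lemma \ref{lrules}, both $\tau_Ye^{-\pi\ii\slk}$ and $\G_Ye^{-\pi\ii\slk}$ are functions $f$ on $H'$ satisfying
\[
f(w+jx)\,\kappa(x)\,e^{2\pi\ii\lk(w,x)}=f(w).
\]
Taking $x\in\ker j$ shows that all solutions are supported on one and the same coset of $jH$. A solution is determined by its value at one point of that coset. Hence the solutions form a space of dimension at most one. The second function is $\sum_x\kappa(x)e^{2\pi\ii\lk(w,x)}$, the Fourier transform of $\kappa$, and is therefore nonzero.
\end{proof}

\begin{lemma}\label{lrecip}
Let $Y$ be obtained from an acyclic $Y_0$ by flat surgery on $K$, with trace $N$. For Wilson graphs $W$ in the exterior of $K$,
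\[
\sum_{a\in A^k}\G_{Y_0}(W\sqcup aK)\doteq e^{\pi\ii\sigma(N;\h)/4}\,\G_Y(W).
\]
In particular, $\G_Y$ is not identically zero.
\end{lemma}
\begin{proof}
Let $E$ be the exterior of $K$. For $v\in Q^k$, write $v\mathbf m$ and $v\mathbf l$ for the meridians and framed longitudes with coefficients $v$. The quotients of $H_1(E;Q)$ by these two families of classes are $H_1(Y_0;Q)$ and $H_1(Y;Q)$, respectively. Since $Y_0$ is acyclic, the meridians identify $H_1(E;\h)$ with $\h^k$. Then $a\mathbf l$ corresponds to $Ba$, where $B$ is the symmetric linking operator of $K$, and $\sigma(N;\h)=\sign B$.

For $x\in H_1(E;Q)$, represented by $X$, and for $a\in\h^k$, put
\[
f_x(a)=\chi(X)e^{\pi\ii\slk(W\sqcup X\sqcup aK)}
=\chi(X)\,e^{\pi\ii\left(s_x+2(u_x|a)+(Ba|a)\right)} .
\]
Here $s_x=\slk(W\sqcup X)$ is computed in $Y_0$, and $u_x\in\h^k$ is the class of $W\sqcup X$. The holonomy along $\mathbf m$ and $\mathbf l$ is trivial, so $\chi(v\mathbf m)=\chi(v\mathbf l)=1$. Therefore
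\[
f_{x+v\mathbf m}(a)=e^{2\pi\ii(v|a)}f_x(a),\qquad f_{x+v\mathbf l}(a)=f_x(a+v).
\]
Choose a smooth compactly supported function $\varphi$ on $\h^k$ whose $Q^k$-translates sum to $1$. The series $\Sigma=\sum_x\int f_x\varphi$ converges absolutely: up to phases, its terms are the values at $u_x$ of a fixed Schwartz function, and $x\mapsto u_x$ is a finite-to-one map to a translated lattice.

Sum first over the meridians. The Poisson formula gives
\[
\Sigma\doteq\sum_{a\in(Q^*)^k}\varphi(a)\,\G_{Y_0}(W\sqcup aK)=\sum_{a\in A^k}\G_{Y_0}(W\sqcup aK).
\]

Now sum first over the longitudes. The subgroup $S=\{v\in Q^k: v\mathbf l=0\}$ is a lattice of full rank in $\ker B$. The class of $x$ in $H_1(Y;Q)$ contributes the Fresnel integral $\int_{\h^k/S}f_x$. To justify this unfolding, insert a Gaussian factor in the directions orthogonal to $\ker B$ and let it tend to $1$; the decay above is uniform in this limit. Integration over the torus $\ker B/S$ gives zero unless $u_x$ lies in the image of $B$, that is, unless $[W]+x$ is torsion in $Y$. In that case the integral is a fixed positive multiple of
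\[
e^{\pi\ii\sign(B)/4}\,\chi(X)\,e^{\pi\ii\left(s_x-(B^{-1}u_x|u_x)\right)} .
\]
The expression $s_x-(B^{-1}u_x|u_x)$ is the self-linking number of $W\sqcup X$ in $Y$. This proves the formula.

Adding meridians with labels $b\in(Q^*)^k$ to $W$ turns its left side into a Fourier transform on $A^k$. By Lemma \ref{lacyc}, it is nonzero for some $W$ and $b$.
\end{proof}

\begin{proposition}\label{pdelta}
There is a unique class $\delta(Q,G)\in H^3(G,U(1))$ such that, for all $Y$ and $W$,
\[
\tau_Y(W)\doteq\delta(Q,G)(Y)\;e^{\pi\ii\rho(Y)/4}\,\G_Y(W).
\]
It is compatible with pullback and additive for orthogonal sums of lattices.
\end{proposition}
\begin{proof}
For acyclic $Y_0$, Lemma \ref{lacyc} gives a constant $r(Y_0)$ with $\tau_{Y_0}=r(Y_0)e^{\pi\ii\rho(Y_0)/4}\G_{Y_0}$. Let $Y$ be obtained from $Y_0$ by flat surgery. By \eqref{surg}, \eqref{rho} and Lemma \ref{lrecip}, the same identity holds on $Y$ with a unique constant $r(Y)\doteq r(Y_0)$. Thus $\sgn r$ is defined for all $G$-manifolds and is invariant under flat surgery.

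The group $H_1(Y\#Y';Q)$ contains $H_1(Y;Q)\oplus H_1(Y';Q)$ with torsion-free quotient. Hence $\G_{Y\#Y'}(W\sqcup W')=\G_Y(W)\G_{Y'}(W')$. Choosing $W$ and $W'$ with nonzero Gauss sums, we see from \eqref{sum} that $\sgn r$ is multiplicative. On $S^1\times S^2$ with holonomy $g$, the group $H_1=Q^g$ is torsion-free. So $\G(\emptyset)=1$ and $r=1$ there. By (B), $\sgn r$ is a character of $H_3(G)$; in particular $r$ never vanishes. The last assertion holds because $\tau$, $e^{\pi\ii\rho/4}$ and $\G$ are all compatible with pullback and multiplicative.
\end{proof}

\subsection{Passing to a sublattice}

\begin{proposition}\label{psub}
If $Q_0\subset Q$ is a $G$-stable sublattice of finite index, then $\delta(Q_0,G)=\delta(Q,G)$.
\end{proposition}
\begin{proof}
By additivity, we may add to both lattices a summand on which $G$ acts faithfully. Put $I=Q/Q_0$. Let $\mathcal B=V_Q$, viewed as an $I$-graded algebra in $\Rep V_{Q_0}$. Then $\D=\D(V_Q,G)$ is the category of local $\mathcal B$-modules in $\D^0=\D(V_{Q_0},G)$. We mark objects attached to $Q_0$ by a superscript $0$. For $\la\in Q^*$, the module $M^0_\la$ has trivial monodromy with $\mathcal B$, and $M_\la=M_\la^0\boxtimes\mathcal B$, compatibly with Lemma \ref{lfun}.

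Represent $x\in H_1(Y;I)$ by a graph colored by homogeneous summands of $\mathcal B$, with coupons given by the multiplication of $\mathcal B$ and its inverse on these summands. Call this graph $x_{\mathcal B}$. The algebra $\mathcal B$ is equivariant and commutative, with trivial twist. So for a $Q^*$-labeled graph $W$, the number $\tau^0_Y(W\sqcup x_{\mathcal B})$ depends only on $x$. We claim that
\begin{equation}\label{cond}
\tau_Y(W)\doteq\sum_{x\in H_1(Y;I)}\tau_Y^0(W\sqcup x_{\mathcal B}).
\end{equation}

To prove this, compute the left side from \eqref{tau}. The tensor product over $\mathcal B$ of two adjacent strands is the image of the idempotent that joins them by a $\mathcal B$-line. Up to a positive factor, a diagram in $\D$ therefore has the same value as that diagram in $\D^0$ with its strands joined by $\mathcal B$-lines into a connected graph.

Next, let $M$ be a simple object of $\D_g$ and $X$ a simple object of $\D_g^0$. By Frobenius reciprocity, $M$ occurs in $X\boxtimes\mathcal B$ with multiplicity $[M:X]$, and $\sum_X(\dim X)[M:X]=|I|\dim_\D M$. Hence the color $\sum_M(\dim_\D M)M$ of a component of $\ell$ may be replaced by a positive multiple of the local part of $\sum_X(\dim X)\,X\boxtimes\mathcal B$. The projection to the local part is a $\mathcal B$-line that encircles the strand and acts on it at both ends, as in \cite[Section 4]{KO}. We insert it on every arc of the diagram, including the arcs of $W$, where it is the identity.

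All $\mathcal B$-lines are now attached only to one another. We have obtained the diagram $\ell\cup W$ that defines $\tau_Y^0(W)$, together with a disjoint connected $\mathcal B$-colored graph $\Theta$. Since $\Theta$ contains a meridian of every arc, $\pi_1(\Theta)$ maps onto $\pi_1(Y)$. Expanding $\mathcal B$ into its summands gives a sum over $H_1(\Theta;I)$, which maps onto $H_1(Y;I)$. The factor $\xi$ is the same for both lattices. This proves \eqref{cond}.

Suppose that $x$ does not lift to $H_1(Y;Q)$. Then it has nonzero image under the connecting map to $H_0(Y;Q_0)$. So the class of $W\sqcup x_{\mathcal B}$ in $H_1(Y;Q_0^*/Q_0)$ is not the class of a Wilson graph. By Proposition \ref{pdelta} and Lemma \ref{lrecip}, $\tau_Y^0$ is nonzero on some Wilson graph. Lemma \ref{lrules}(iii) now shows that the term of $x$ vanishes.

If $x$ lifts to a $Q$-labeled graph $X$, then $x_{\mathcal B}=\chi(X)X$, by the definition of $\chi$. Insert Proposition \ref{pdelta} for $Q_0$ into \eqref{cond}. The sum over $x$ and the sum defining $\G^0_Y$ combine into a positive multiple of $\G_Y(W)$. Thus the class $\delta(Q_0,G)$ satisfies the identity that defines $\delta(Q,G)$.
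\end{proof}

By Lemma \ref{lstd} and Proposition \ref{psub}, the class $\delta(Q,G)$ depends only on the rational quadratic space $\QQ\otimes Q$ with its $G$-action. Indeed, any two lattices with standard actions in this space have a common sublattice of finite index.

\subsection{Reduction to cyclic groups}

\begin{lemma}\label{ldetect}
Suppose that a class $\delta(U)\in H^3(G,U(1))$ is given for every finite group $G$ and every isomorphism class of positive-definite rational quadratic spaces $U$ with $G$-action. Assume that $\delta$ is compatible with pullback, is additive for orthogonal sums, and vanishes for cyclic groups. Then $\delta=0$.
\end{lemma}
\begin{proof}
By restriction to Sylow subgroups and additivity, we may assume that $G$ is a $p$-group and $U$ is irreducible. Choose $H\subset G$ minimal such that $U$ is orthogonally induced from an $H$-stable subspace $U_0$. Let $P$ be the image of $H$ in $O(U_0)$.

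Every abelian normal subgroup of $P$ is cyclic. Otherwise it would have several rational isotypic components in $U_0$. These are orthogonal and are permuted transitively, contrary to the minimality of $H$. Hence $P$ is cyclic, dihedral, semidihedral or generalized quaternion \cite{Ro}.

The last two cases also contradict minimality. Let $\zeta$ be a root of unity whose order is that of a cyclic subgroup of index two in $P$. If $P$ is semidihedral, then $U_0=\QQ(\zeta^2)\oplus\zeta\,\QQ(\zeta^2)$. The invariant forms are the multiples of the trace form by elements of $\QQ(\zeta^2+\zeta^{-2})$. If $P$ is quaternion, then $U_0=\QQ(\zeta)\oplus\QQ(\zeta)j$. The invariant forms are the multiples of the trace form by elements of $\QQ(\zeta+\zeta^{-1})$. In both cases the two summands are orthogonal and are permuted transitively by $P$.

Thus $P$ is cyclic or dihedral. The action on $U$ factors through an iterated wreath product $P\wr C_p\wr\dots\wr C_p$, acting on an orthogonal sum of copies of $U_0$. It suffices to prove that $\delta$ vanishes for these actions.

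First let $P=C_n\rtimes C_2$ be dihedral. In the Hochschild--Serre spectral sequence, the terms contributing to $H_3(P)$ are $H_0(C_2,H_3(C_n))$, $H_2(C_2,H_1(C_n))$ and $H_3(C_2)$. The first comes from $C_n$. The other two come from the infinite dihedral group $C_2*C_2$, hence from two subgroups of order two. So $H_3(P)$ is generated by cyclic subgroups, and $\delta(U_0)=0$.

Cyclic groups and dihedral $2$-groups $\Gamma$ have the following property: $H_1(\Gamma)$ is a direct sum of isomorphic images of cyclic subgroups $Z_i\subset\Gamma$. This property passes to $\Gamma\wr C_p$, since $H_1(\Gamma\wr C_p)=H_1(\Gamma)\oplus C_p$. We claim that, for a $p$-group with this property, $H_3(\Gamma\wr C_p)$ is generated by the homology of $\Gamma^p$ and of cyclic subgroups. The lemma follows from the claim by induction, because $\delta$ vanishes on the base $\Gamma^p$ by additivity.

Consider the spectral sequence $E^2_{s,t}=H_s(C_p,H_t(\Gamma^p))$. The terms $E^2_{0,3}$ and $E^2_{3,0}$ come from $\Gamma^p$ and $C_p$. The module $H_1(\Gamma^p)$ is induced, so $E^2_{2,1}=0$. For odd $p$, the module $H_2(\Gamma^p)$ is induced as well, and the claim follows.

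For $p=2$, the module $H_2(\Gamma^2)$ is the sum of an induced module and the modules $Z_i\otimes Z_i$. Hence $E^2_{1,2}=\bigoplus_i\ZZ/2$, and its $i$th summand comes from $Z_i\wr C_2$. So we may assume that $\Gamma=\langle z\rangle$ is cyclic of even order $n$. Then the base and the top group generate a subgroup of index at most two in $H_3(\Gamma\wr C_2)$. Let $c_2\in H^4(\Gamma\wr C_2,\ZZ)$ be the second Chern class of the standard two-dimensional monomial representation. Its restrictions to the base and to the top group are killed by $n$. The product of $(z,1)$ with the transposition generates a cyclic group of order $2n$. On it, the representation is $\psi\oplus\psi^{n+1}$ with $\psi$ faithful, so $c_2$ restricts to a class of order $2n$. This cyclic group therefore supplies the missing generator.
\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{main}
Let $Q$ be a positive-definite even lattice, and let a finite group $G$ act monomially on $V_Q$. For every $G$-manifold $Y$ and every Wilson graph $W\subset Y$, the invariant defined by the twisted $V_Q$-modules is
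\begin{equation}\label{formula}
\tau_Y(W)=\sqrt{\frac{|H_1(Y;A)|}{|H_0(Y;A)|}}\;\,e^{\pi\ii\rho(Y)/4}\,\sgn\G_Y(W).
\end{equation}
\end{theorem}
\begin{proof}
We first show that $\delta(Q,G)=0$. By Propositions \ref{pdelta} and \ref{psub} and Lemma \ref{ldetect}, it is enough to treat a cyclic group $G=\langle g\rangle$. We may further assume that the action is standard and that $\QQ\otimes Q$ is faithful and irreducible. Let $m>1$ be the order of $g$. Then $g$ has no fixed vectors, so $H_1(Y_m;Q)=H_1(G,Q)=0$ and $\G_{Y_m}(\emptyset)=1$. The unknot with framing $m$, colored by a simple $g$-twisted module $X$, evaluates to $\dim X$ times the scalar $e^{2\pi\ii mL_0}$. By \eqref{tau}, \eqref{weight} and \eqref{lens},
\[
\tau_{Y_m}(\emptyset)\doteq e^{-\pi\ii c/4}\exp\Bigl(\frac{\pi\ii m}2\sum_ja_j(1-a_j)\Bigr)=e^{\pi\ii\rho(Y_m)/4}.
\]
Since $Y_m$ generates $H_3(G)$, we obtain $\delta=0$.

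It remains to find the absolute value. Two Wilson graphs with the same class in $H_1(Y;A)$ differ by a class from $H_1(Y;Q)$. By Lemma \ref{lrules}, $|\tau_Y|$ therefore takes a single nonzero value $\mu(Y)$ on Wilson graphs, and takes it exactly on one class of $H_1(Y;A)$. Put
\[
\nu(Y)=\mu(Y)^2\,|H_0(Y;A)|/|H_1(Y;A)| .
\]

Let $Y'$ be obtained from $Y$ by flat surgery on a knot $K$, and let $K'$ be a meridian of $K$. Let $\Lambda$ and $\Lambda'$ be the kernels of the maps $A\to H_1(Y;A)$ and $A\to H_1(Y';A)$ defined by $K$ and $K'$. Choose $W$ with $\tau_Y(W)\ne0$. By \eqref{surg}, the function $b\mapsto\tau_{Y'}(W\sqcup bK')$ is, up to a phase, the unitary Fourier transform of $a\mapsto\tau_Y(W\sqcup aK)$. Parseval's identity gives $|\Lambda|\mu(Y)^2=|\Lambda'|\mu(Y')^2$. The cokernels of the two maps are isomorphic, since both are the homology of the knot exterior modulo its boundary. Hence $|\Lambda|\,|H_1(Y;A)|=|\Lambda'|\,|H_1(Y';A)|$. As $H_0$ is unchanged, $\nu(Y)=\nu(Y')$.

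By \eqref{sum} and the Mayer--Vietoris sequence, $\nu$ is multiplicative under $\#$ and equals $1$ on $S^1\times S^2$. By (B), it is a positive character of a finite group. Thus $\nu=1$.
\end{proof}

We now drop the assumption that the action is monomial. A finite $p$-group of automorphisms of $V_Q$ preserves a Cartan subalgebra of the reductive Lie algebra $(V_Q)_1$ \cite{BM}. All Cartan subalgebras are conjugate under inner automorphisms, and these extend to $V_Q$. So every $p$-group becomes monomial after conjugation, and \eqref{formula} applies to it.

\begin{theorem}\label{unique}
Let $Q$ be a positive-definite even lattice and $G$ any finite group of automorphisms of $V_Q$. Up to equivalence, there is exactly one $G$-crossed braided extension of $\Rep V_Q$ that induces the natural categorical action of $G$ and satisfies \eqref{formula} on each Sylow subgroup. It is the category of twisted $V_Q$-modules, and its equivariantization is the modular tensor category $\Rep V_Q^G$.
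\end{theorem}
\begin{proof}
The category $\D(V_Q,G)$ has these properties by Theorems \ref{torb} and \ref{main}. Any other extension with the same action is obtained from it by a class $\omega$ as in \eqref{torsor}, and its invariants are $\omega(Y)\tau_Y(W)$. On every $Y$, some $\tau_Y(W)$ is nonzero. So \eqref{formula} forces $\omega$ to vanish on each Sylow subgroup, and hence $\omega=0$.
\end{proof}

The proof also gives a finite procedure. Construct any extension with the required action by the method of \cite{ENO}. Compare its invariants with \eqref{formula} on generators of $H_3$ of the Sylow subgroups, and correct its associator by the resulting class. Only untwisted modules and lattice data enter this computation.

\section{Unimodular lattices and anomalies}\label{sex}

In this section $Q$ is even and unimodular. Then $\D(V_Q,G)=\Vect_G^\omega$, where $\omega$ is the anomaly, and $\Rep V_Q^G$ is the Drinfeld center of $\Vect_G^\omega$. The orbifold construction, which adjoins to $V_Q^G$ a summand from every twisted sector to give a holomorphic vertex algebra, is possible exactly when $\omega=0$; see \cite{EG}.

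\subsection{The anomaly and the Pontryagin class}
Identify $H^3(G,U(1))$ with $H^4(G,\ZZ)$. We choose the sign so that $u^2$ takes the value $e^{2\pi\ii/m}$ on $Y_m$, where $u$ is the Chern class of the character $g\mapsto e^{2\pi\ii/m}$.

\begin{corollary}\label{canom}
For a monomial action on $V_Q$, the anomaly is given by
\[
\omega(Y)=e^{\pi\ii\rho(Y)/4}\,|T|^{-1/2}\sum_{x\in T}\chi(X)e^{\pi\ii\slk(X)},\qquad T=\mathrm{Tors}\,H_1(Y;Q).
\]
If all $\eta_g$ take the values $\pm1$, then $8\omega=-4p_1(\h)$. In particular, a group $G\subset O(Q)$ of odd order, lifted to $V_Q$ with signs $\pm1$, admits the orbifold construction if and only if $p_1(\h)=0$.
\end{corollary}
\begin{proof}
The summand $\kappa(x)$ is a quadratic function refining the nondegenerate linking form on $T$, so the sum has absolute value $|T|^{1/2}$. The first assertion is thus Theorem \ref{main}.

Write $\kappa=\kappa_0\,e^{2\pi\ii\lk(\cdot,y)}$, where $\kappa_0(-x)=\kappa_0(x)$. If $\chi=\pm1$, then $\kappa(-x)=\pm\kappa(x)$, so $4y=0$. The normalized sum equals $\kappa_0(y)^{-1}$ times the normalized Gauss sum of $\kappa_0$. Both factors are eighth roots of unity. Hence $\omega(Y)^8=e^{2\pi\ii\rho(Y)}$.

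By \eqref{rho}, $e^{2\pi\ii\rho}$ is a character of $H_3(G)$. For a cyclic group with eigenvalues $e^{2\pi\ii k_j/m}$, formula \eqref{lens} identifies it with $-2\sum_jk_j^2u^2=-4p_1(\h)$. Lemma \ref{ldetect}, applied to the difference of these two classes, gives
\begin{equation}\label{pont}
e^{2\pi\ii\rho}=-4p_1(\h)
\end{equation}
for every $G$ and every rational $\h$.
\end{proof}

\subsection{Permutations}
Let $Q=L^{\oplus n}$, where $L$ is even unimodular of rank $8d$, and let $G=S_n$ permute the factors. The Gauss sum is that of $L$ on the associated $n$-fold cover of $Y$, with trivial group. Its phase is $1$, by Theorem \ref{main} applied to $\Rep V_L=\Vect$. The defect $\rho$ is $8d$ times that of the permutation representation $\RR^n$. By \eqref{pont},
\[
\omega=-4d\,p_1(\RR^n).
\]
This recovers, for lattice algebras, the dependence of the permutation anomaly on the central charge modulo $24$ found in \cite{EG}.

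\subsection{A binary dihedral group}
Let $G\subset SU(2)$ be the binary dihedral group of order $24$, with normal subgroup $\langle z\rangle$ of order $12$. The group $H_3(G)=\ZZ/24$ is generated by $Y=S^3/G$. Suppose that $G$ acts on $Q$ and that no element $g\ne1$ has a nonzero fixed vector. Then $c=8k$, and $\CC\otimes\h$ contains $2k$ copies of each of the two faithful two-dimensional representations.

Such lattices exist for every $k$. For $k=1$, take a maximal order containing $G$ in the quaternion algebra $(-1,-1)$ over $\QQ(\sqrt3)$. A left ideal whose reduced norm is the inverse different is even and unimodular for the trace form.

The operator $1-z$ is invertible on $Q$. Hence $G$ has no homology or cohomology with coefficients in $Q$ or in $\Hom(Q,\CC^\times)$. It follows that $G$ lifts to $V_Q$, uniquely up to conjugation by the torus, and that $\G_Y(\emptyset)=1$. The $G$-signature theorem \cite{APS} gives
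\[
\rho(Y)=\frac1{24}\sum_{g\ne1}\bigl(c-\mathrm{tr}_\h\,g\bigr)\cot^2\frac{\theta_g}2 ,
\]
where $e^{\pm\ii\theta_g}$ are the eigenvalues of $g$ on $\CC^2$. The elements of orders $12$, $6$, $4$, $3$ and $2$ contribute $224k$, $24k$, $112k$, $8k$ and $0$ to the sum. Therefore $\rho(Y)=46k/3$, and
\[
\omega(Y)=e^{-2\pi\ii k/12}.
\]
So the orbifold construction is possible exactly when the rank of $Q$ is divisible by $96$. In rank $48$, the anomaly is the element of order two in $H^4(G,\ZZ)$. It vanishes on every abelian subgroup, since these are cyclic of order dividing $12$. Thus, for every such lattice of rank $48$, all level-matching conditions hold and yet the orbifold does not exist.

\end{document}
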